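\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ns}{\mathsf{N}}
\newcommand{\Ms}{\mathsf{M}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Prevention of blow-up by additive noise]{Prevention of blow-up by additive noise for the three-dimensional Navier-Stokes equations up to the Lions' exponent}
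\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Flandoli and Luo (2021, Probab. Theory Related Fields, \textbf{180}, 309--363) showed that a transport noise can prevent, with high probability, the blow-up of the three-dimensional Navier-Stokes equations in vorticity form. For additive noise, Hofmanov\'a, Zhu and Zhu, and then Yamazaki for fractional diffusion, showed that weak solutions remain non-unique in law. We prove that a purely additive Gaussian noise does prevent blow-up. For every diffusion exponent from one up to five quarters and every ball of regular initial data and forces, we construct a smooth, finite-dimensional, additive noise such that, with probability as close to one as desired, all of these data generate global strong solutions. On the same event Leray solutions are unique. The proof derives an eddy viscosity of any prescribed size from the unmodified equations.
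\end{abstract}
\maketitle

\section{Introduction}

Leray \cite{L34} constructed global weak solutions of the three-dimensional (3-d) Navier-Stokes (NS) equations. Lions \cite{L69} observed that they are unique if the Laplacian is replaced by a power of order at least $\frac54$. Throughout, $x\in\mathbb{T}^3=(\mathbb{R}/2\pi\mathbb{Z})^3$, and the generalized NS equations read
\begin{equation}\label{GNS}
\partial_t u+(-\Delta)^m u+\Div(u\otimes u)+\nabla\pi=f,\qquad \nabla\cdot u=0 .
\end{equation}
The classical case is $m=1$, and the energy is supercritical whenever $m<\frac54$.

Many negative results are now available in the supercritical range. Weak solutions of finite energy are not unique, by Buckmaster and Vicol \cite{BV19} for $m=1$ and by \cite{BCV22,LT20} for $m\in[1,\frac54)$. For $m=1$, non-uniqueness of Leray solutions was obtained with a singular force in \cite{ABC22}, and from singular data in \cite{HWY25,HQSZ26}. Finite-time blow-up under a smooth force was reported in \cite{O26}; see also \cite{LR26}.

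It has long been asked whether random forcing improves this picture. The standard model is
\begin{equation}\label{SNS}
du+[(-\Delta)^m u+\Div(u\otimes u)+\nabla\pi]\,dt=f\,dt+G\,dB,\qquad \nabla\cdot u=0,
\end{equation}
where the noise is additive, i.e., $G$ does not depend on $u$. Martingale solutions exist \cite{FG95}, and for $m=1$ and non-degenerate noise one can select Markov solutions with the strong Feller property \cite{DD03,FR08}. Hofmanov\'a, Zhu and Zhu \cite{HZZ19} proved that weak solutions of \eqref{SNS} with $m=1$ are not unique in law. Yamazaki \cite{Y22} extended this to $m\in(\frac{13}{20},\frac54)$. The solutions in these two works are not of Leray's class. They leave open the question that motivated the subject: can additive noise keep the strong solution from blowing up, and hence keep Leray solutions unique?

The positive results known to us for large data use noise that depends on the solution. Linear multiplicative noise acts as a damping \cite{GV14}. Flandoli and Luo \cite{FL21}, building on a scaling limit of Galeati \cite{G20}, proved that a high-frequency transport noise in the vorticity equation yields global solutions with high probability. We refer to Agresti \cite{A26} for further results on transport noise, and to Chen \cite{C26} for a noise of additive type combined with a linear multiplicative one. Transport noise is usually justified as the effect of small scales that are driven by additive noise. The derivations in \cite{FP22,DP22} start from two-scale models, in which the small scales are a separate unknown with a strong damping of their own.

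We answer the question affirmatively, in the high-probability sense of \cite{FL21}, for the equations \eqref{SNS} themselves and all $m\in[1,\frac54)$. To our knowledge this is the first result of its kind for purely additive noise.

The mechanism is eddy viscosity. The main obstacle is that the forced small scales obey the NS equations too. They must have a small Reynolds number in order to be stable, and for $m=1$ a single scale then changes the viscosity only by a small fraction. We therefore use many widely separated scales and homogenize them one at a time. Each scale is a single Kolmogorov mode $\ee\cos(\kappa\cdot x)$ driven by a single real Brownian motion. The shear flow that it creates solves the nonlinear equations exactly, however large the Gaussian amplitude becomes, and its parity yields stability estimates that are uniform in $|\kappa|$.

Several ideas here come from earlier work. The scale-by-scale increase of the viscosity under random stirring was predicted by formal renormalization in \cite{FNS77,YO86}. The long-wave dynamics of the steady Kolmogorov flow goes back to \cite{MS61}. The role of parity in the formal computation of eddy viscosities is explained in \cite{FSS87,DF91}. Iterated homogenization over shear flows was used for passive scalars in \cite{BO02,AV25}. The deduction of regularity from a large effective viscosity follows \cite{FL21}.

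\section{Statement of main results}

We fix $m\in[1,\frac54)$, and constants may depend on $m$. Velocities and forces are real, divergence-free and mean-zero.

\begin{define}
Let $T>0$. A \emph{Kolmogorov noise} on $[0,T]$ is a process
\begin{equation}\label{noise}
\W(t,x)=\sum_{i=1}^{J}\sigma_i\,\ee_i\cos(\kappa_i\cdot x)\,B^i(t\wedge T).
\end{equation}
Here $\sigma_i>0$, $\kappa_i\in\mathbb{Z}^3\setminus\{0\}$ and the unit vectors $\ee_i\perp\kappa_i$ are deterministic, and the $B^i$ are independent real Brownian motions on $(\Omega,\mathscr{F},\mathbf{P})$.
\end{define}

We consider
\begin{equation}\label{main}
du+[(-\Delta)^m u+\Div(u\otimes u)+\nabla\pi]\,dt=d\F+d\W,\qquad \nabla\cdot u=0,\qquad u(0)=u^{\mathrm{in}} .
\end{equation}
The path $\F$ represents any other forcing, e.g., $\F(t)=\int_0^{t\wedge T}f\,ds$. We denote by $\mathscr{D}_R$ the set of pairs $(u^{\mathrm{in}},\F)$ such that $\F(0)=0$, $\F$ is constant on $[T,\infty)$, and
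\[
\norm{u^{\mathrm{in}}}_{H^6}+\norm{\F}_{C^{1/4}([0,T];H^8)}\le R .
\]
A \emph{strong solution} on an interval $I$ is a function in $C(I;H^6)$ that satisfies the equation integrated in time. We also write
\[
v=\sum_{n\in\mathbb{Z}^3}\hat v(n)e^{in\cdot x},\qquad \norm{v}_{\X^s}\triangleq\sum_{n}\max\{1,|n|\}^s|\hat v(n)| .
\]

\subsection{Eddy viscosity from additive noise}
Let $\chi\triangleq 1_{[0,T]}$. We compare \eqref{main} with
\begin{equation}\label{eddy}
dU+[(-\Delta)^mU-\nu\chi\Delta U+\Div(U\otimes U)+\nabla\Pi]\,dt=d\F,\qquad \nabla\cdot U=0,\qquad U(0)=u^{\mathrm{in}} .
\end{equation}
For $T'\ge T$ we measure the distance by
\[
\mathrm{d}(u,U)\triangleq\norm{u-U}_{L^8(0,T';H^{-2})}+\norm{u-U}_{L^8(T+1,T';\X^0)},
\]
where the second term is omitted if $T'\le T+1$.

\begin{theorem}\label{ThmA}
Let $\nu,R,\lambda_*>0$, $0<T\le T'$ and $\delta\in(0,1)$. Let $\mathscr{D}\subset\mathscr{D}_R$ be a set of data for which \eqref{eddy} has strong solutions $U$ that are uniformly bounded in $C([0,T'];H^6)$. Then there exist a Kolmogorov noise on $[0,T]$ with $\min_i|\kappa_i|\ge\lambda_*$, and an event of probability greater than $1-\delta$, on which the following holds. For every $(u^{\mathrm{in}},\F)\in\mathscr{D}$, the equation \eqref{main} has a strong solution $u$ on $[0,T']$, and $\mathrm{d}(u,U)\le\delta$.
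\end{theorem}

\subsection{Prevention of blow-up}
Theorem \ref{ThmA} with a large $\nu$ leads to our main result.

\begin{theorem}\label{ThmB}
Given $R,T>0$ and $\iota\in(0,1)$, there exist a Kolmogorov noise $\W$ on $[0,T]$ and an event $\Omega_0$ with $\mathbf{P}(\Omega_0)>\iota$ on which the following holds. For every $(u^{\mathrm{in}},\F)\in\mathscr{D}_R$, the equation \eqref{main} has a strong solution on $[0,\infty)$.
\end{theorem}

Let $\mathcal{G}\triangleq\F+\W$. We call $u$ a \emph{Leray solution} of \eqref{main} if it is a distributional solution such that $v\triangleq u-\mathcal{G}$ is weakly continuous in $L^2$, belongs to $L^2_{\mathrm{loc}}([0,\infty);H^m)$, and satisfies for all $t$
\begin{equation}\label{EI}
\tfrac12\norm{v(t)}_{L^2}^2+\int_0^t\norm{v}_{\dot H^m}^2\,ds\le\tfrac12\norm{u^{\mathrm{in}}}_{L^2}^2-\int_0^t\langle(u\cdot\nabla)\mathcal{G}+(-\Delta)^m\mathcal{G},v\rangle\,ds .
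\end{equation}
This is the pathwise energy inequality that limits of Galerkin approximations satisfy.

\begin{corollary}\label{Cor}
On $\Omega_0$, every Leray solution with data in $\mathscr{D}_R$ coincides with the strong solution for all times. Consequently, if two martingale solutions have the same deterministic data in $\mathscr{D}_R$ and their paths are Leray solutions, then their laws differ by less than $1-\iota$ on every measurable set.
\end{corollary}

\begin{remark}
The time $T$ may be arbitrarily short or long. Up to time $T$ the noise is an ordinary time-homogeneous Wiener process. Thus a time-homogeneous additive noise keeps the strong solutions alive beyond any prescribed time with probability greater than $\iota$. That noise satisfies the hypotheses of \cite{HZZ19,Y22}, so the weak solutions that it drives are nevertheless non-unique in law.
\end{remark}

\begin{remark}
The event $\Omega_0$ does not depend on the data, so $u^{\mathrm{in}}$ and $\F$ may be random and may even anticipate $\W$. In particular, $\F$ may contain any $H^8$-valued Wiener process stopped at $T$, since such a process lies in a fixed ball of $C^{1/4}([0,T];H^8)$ with high probability. Hence the total noise may be non-degenerate. Theorem \ref{ThmB} also covers every smooth force on a bounded time interval. Any periodic example of blow-up of the kind in \cite{O26} is therefore removed with probability greater than $\iota$. Our proofs do not use \cite{O26}.
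\end{remark}

\begin{remark}
As in \cite{FL21}, the noise depends on $R,T,\iota$ and is large in $L^2$. The proof gives $\sigma_i=2\epsilon|\kappa_i|^{2m}$ with $J\epsilon^2$ determined by $\nu$, so the noise can be made arbitrarily small in $H^{-s}$ for any $s>2m$. We do not prove almost sure regularity, nor regularity under every non-degenerate noise. The method needs $m\ge1$, because a stable mode of frequency $\lambda$ contributes an eddy viscosity of order at most $\lambda^{2m-2}$.
\end{remark}

\section{Preliminaries}

We write $\PP$ for the Leray projection, $P_\xi$ for the orthogonal projection onto $\xi^\perp$, $(\nabla v)_{ij}=\partial_jv_i$, and
\[
\Q(v,w)\triangleq\tfrac12\PP\Div(v\otimes w+w\otimes v).
\]

\subsection{Anisotropic viscosities}
A \emph{tensor} is a linear map $\Ns$ of $\mathbb{R}^{3\times3}$ into itself, with operator norm $|\Ns|$. We put $\Ns[\xi]v\triangleq\Ns(v\otimes\xi)\xi$. Let $\mathscr{A}_K$ be the set of tensors such that $|\Ns|\le K$ and
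\[
v\cdot\Ns[\xi]v\ge-\tfrac12|\xi|^2|v|^2\qquad\text{whenever } v\perp\xi .
\]
For $\Ns\in\mathscr{A}_K$, let $\Lambda=\Lambda_{\Ns}$ be the Fourier multiplier with the matrix symbol
\begin{equation}\label{symbol}
\Lambda(t,\xi)\triangleq|\xi|^{2m}\mathrm{Id}+\chi(t)P_\xi\Ns[\xi]P_\xi .
\end{equation}
On divergence-free fields, $\Lambda=(-\Delta)^m-\chi\PP\Div(\Ns\nabla\,\cdot)$. The symbol is real, even in $\xi$, and commutes with $P_\xi$. For $|\xi|\ge1$ and $v\in\mathbb{C}^3$,
\begin{equation}\label{coercive}
\operatorname{Re}\,\bar v\cdot\Lambda(t,\xi)v\ge\tfrac12|\xi|^{2m}|v|^2,\qquad |\nabla_\xi^i\Lambda(t,\xi)|\lesssim_K|\xi|^{2m-i}\quad(i=0,1,2).
\end{equation}
We denote by $\mathrm{E}(\Ns,\F)$ the equation
\[
du+[\Lambda_{\Ns}u+\Q(u,u)]\,dt=d\F .
\]
Thus \eqref{main} is $\mathrm{E}(0,\F+\W)$. The following standard fact is proved in the Appendix.

\begin{lemma}\label{LemCont}
Let $\Ns\in\mathscr{A}_K$ and $(u^{\mathrm{in}},\F)\in\mathscr{D}_R$. Then $\mathrm{E}(\Ns,\F)$ has a unique maximal strong solution. Suppose that its norm in $L^8_t\X^0$ on the part of its lifespan within $[0,T']$ is at most $R$, or that some distributional solution with the same data has norm at most $R$ in $L^8(0,T';\X^0)$. Then the strong solution exists on $[0,T']$, agrees with that distributional solution, and is bounded in $C([0,T'];H^6)$ by a constant depending only on $K,R,T'$.
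\end{lemma}

\subsection{The eddy viscosity of one mode}
Let $(\omega,\ee)$ be a \emph{frame}, i.e., an orthonormal pair in $\mathbb{R}^3$. For $\Ns\in\mathscr{A}_K$ put
\begin{equation}\label{Minf}
\Ms(\xi)\triangleq|\xi|^{2m}\mathrm{Id}+1_{\{m=1\}}P_\xi\Ns[\xi]P_\xi .
\end{equation}
We write $\Ms=\Ms(\omega)$, and $\Ms'[\beta]$ for the derivative at $\omega$ in the direction $\beta$. Differentiating $\xi^{\top}\Ms(\xi)=|\xi|^{2m}\xi^{\top}$ gives
\begin{equation}\label{normal}
\omega\cdot\Ms'[\beta]v=\beta\cdot(v-\Ms v)\qquad\text{for } v\perp\omega .
\end{equation}
For $A\in\mathbb{R}^{3\times3}$ we define $b(s)\triangleq e^{-s\Ms}\ee$, and $b_A$ by
\begin{equation}\label{bA}
\dot b_A+\Ms b_A=s\,\Ms'[A^{\top}\omega]b-Ab+2\omega(\omega\cdot Ab),\qquad b_A(0)=0 .
\end{equation}
This is the first-order response of a plane wave to the velocity gradient $A$. We define the tensor
\begin{equation}\label{Tdef}
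\Tc_{\omega,\ee}(\Ns)A\triangleq-2\int_0^\infty(b\otimes b_A+b_A\otimes b)\,ds .
\end{equation}
Both $b$ and $b_A$ decay exponentially. Hence $\Tc_{\omega,\ee}(\Ns)$ is continuous in the frame and uniformly Lipschitz in $\Ns\in\mathscr{A}_K$. It depends on $\Ns$ only through the symbol $P_\xi\Ns[\xi]P_\xi$.

\subsection{Stability of an oscillating shear flow}
Given $\kappa\in\mathbb{Z}^3\setminus\{0\}$, we set $\lambda\triangleq|\kappa|$, $\theta\triangleq\kappa\cdot x$, and
\[
\Gamma\triangleq\{q\in\mathbb{Z}^3:-\lambda^2/2<q\cdot\kappa\le\lambda^2/2\}.
\]
Every $n\in\mathbb{Z}^3$ is uniquely $n=q+j\kappa$ with $q\in\Gamma$ and $j\in\mathbb{Z}$, and then
\begin{equation}\label{zone}
|q+j\kappa|\ge\max\{|q|,\,|j|\lambda/2\}.
\end{equation}
We write $v_{q,j}\triangleq\hat v(q+j\kappa)$ and $\varrho_q\triangleq\max\{1,|q|\}$. With time norms taken over $(0,T')$, we define
\[
|v|_q\triangleq\sum_j|v_{q,j}|,\qquad\norm{v}_{[p]}\triangleq\sum_{q\in\Gamma}\big\lVert|v|_q\big\rVert_{L^p_t},\qquad\norm{v}_*\triangleq\sum_n\max\{1,|n|\}^2\sup_t|\hat v(t,n)| .
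\]
Since $\Gamma$ represents the group $\mathbb{Z}^3/\kappa\mathbb{Z}$, the inequalities of Minkowski and H\"older give
\begin{equation}\label{algebra}
\norm{v}_{L^p_t\X^0}\le\norm{v}_{[p]}\lesssim_{T'}\norm{v}_*,\qquad\norm{v\otimes w}_{[4]}\le\norm{v}_{[8]}\norm{w}_{[8]} .
\end{equation}
For a vector field $g$ with $g_{q,0}=0$ for all $q$, we also define
\begin{equation}\label{Ynorm}
\gamma_q\triangleq\lambda^{-m}\sum_{j\ge1}\Big(|g_{q,j}+g_{q,-j}|+\frac{\varrho_q}{\lambda}|g_{q,j}-g_{q,-j}|\Big),\qquad\norm{g}_{\Y}\triangleq\sum_{q\in\Gamma}\norm{\gamma_q}_{L^8_t} .
\end{equation}
The part of $g$ that is odd in $\theta$ thus has a smaller weight than the even part.

\begin{proposition}\label{PropStab}
For every $K\ge1$ there exists $\eta=\eta(K)>0$ with the following property. For all $M\ge1$ and $T'>0$ there exist $\lambda_0,\delta_0,C_0>0$, depending only on $K,M,T'$, such that the following holds. Let $\Ns\in\mathscr{A}_K$ and $\lambda\ge\lambda_0$, and let $Z\in C([0,T'];\kappa^\perp)$ be real and satisfy
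\begin{equation}\label{HZ}
\norm{Z}_{L^{16}_t}\le M,\qquad\int_s^t|Z|^2\,dr\le\eta\,(t-s+\lambda^{-2}\log\lambda)\quad\text{for all }0\le s\le t\le T'.
\end{equation}
Put $z\triangleq2\lambda^mZ(t)\cos\theta$. If $\norm{V}_{[8]}\le M$ and $\norm{F}_{[4]}+\norm{g}_{\Y}\le\delta_0$, then
\begin{equation}\label{weq}
\partial_tw+\Lambda_{\Ns}w+2\Q(z+V,w)+\Q(w,w)=\PP\Div F+\PP g,\qquad w(0)=0,
\end{equation}
has a solution with $\norm{w}_{[8]}\le C_0(\norm{F}_{[4]}+\norm{g}_{\Y})$.
\end{proposition}

The point is that the constants do not depend on $\kappa$, although $\nabla z$ is of order $\lambda^{m+1}$. We prove Proposition \ref{PropStab} in Section \ref{SecStab}.

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{ThmB} assuming Theorem \ref{ThmA}}
First consider \eqref{eddy} on $[0,T]$ with data in $\mathscr{D}_R$ and $\nu$ large. Let $z_0$ solve the linear part of \eqref{eddy} with zero initial condition. With $\alpha_n\triangleq|n|^{2m}+\nu|n|^2$,
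\[
\hat z_0(t,n)=e^{-\alpha_nt}\hat\F(t,n)+\int_0^t\alpha_ne^{-\alpha_n(t-s)}\big(\hat\F(t,n)-\hat\F(s,n)\big)\,ds .
\]
Hence $|\hat z_0(t,n)|\lesssim R|n|^{-8}\nu^{-1/4}$ and $\norm{z_0}_{\X^1}\lesssim R\nu^{-1/4}$. As in \cite{LL11}, the difference $v\triangleq U-z_0$ satisfies
\[
\frac{d}{dt}\norm{v}_{\X^0}+\nu\norm{v}_{\X^2}\le\norm{U}_{\X^0}\norm{U}_{\X^1} .
\]
As long as $\norm{v}_{\X^0}\le\norm{u^{\mathrm{in}}}_{\X^0}+1$, the right side is at most $C_R(\norm{v}_{\X^2}+1)$. For large $\nu$ a continuity argument therefore gives
\[
\norm{v(t)}_{\X^0}\le e^{-\nu t/2}\norm{u^{\mathrm{in}}}_{\X^0}+2C_R/\nu .
\]
By Lemma \ref{LemCont}, $U$ exists on $[0,T]$. We fix $\nu$ so large that $\norm{U(T)}_{\X^0}\le\frac14$ for all data in $\mathscr{D}_R$.

After time $T$, both \eqref{main} and \eqref{eddy} reduce to \eqref{GNS} with $f=0$, whose strong solutions obey
\begin{equation}\label{small}
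\frac{d}{dt}\norm{u}_{\X^0}+\norm{u}_{\X^{2m}}\le\norm{u}_{\X^0}\norm{u}_{\X^1} .
\end{equation}
Once $\norm{u}_{\X^0}\le\frac12$, this norm is non-increasing and the solution is global by Lemma \ref{LemCont}. In particular $\norm{U(t)}_{\X^0}\le\frac14$ for $t\ge T$, and the solutions $U$ are uniformly bounded in $C([0,T+2];H^6)$.

We apply Theorem \ref{ThmA} with $\mathscr{D}=\mathscr{D}_R$, $T'=T+2$ and $\delta=\min\{\frac14,1-\iota\}$. On the resulting event $\Omega_0$, each $u$ exists on $[0,T+2]$ and satisfies $\norm{u(t)}_{\X^0}\le\frac12$ at some $t\in(T+1,T+2)$. By \eqref{small} it is global. \qed

\begin{proof}[Proof of Corollary \ref{Cor}]
Let $u$ be the strong solution and $u'$ a Leray solution. The function $u-\mathcal{G}$ is an admissible test function for $u'$. Combining this with \eqref{EI}, as in Serrin's argument \cite{S63}, gives
\[
\norm{(u'-u)(t)}_{L^2}^2\le2\int_0^t\norm{\nabla u}_{L^\infty}\norm{u'-u}_{L^2}^2\,ds .
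\]
Thus $u'=u$ on $\Omega_0$. Both $\Omega_0$ and $u$ are determined by the Brownian paths. For a measurable set $S$ of trajectories, the probability that $u'\in S$ therefore lies between $p_S$ and $p_S+1-\mathbf{P}(\Omega_0)$, where $p_S\triangleq\mathbf{P}(\Omega_0\cap\{u\in S\})$ does not depend on $u'$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmA} assuming Proposition \ref{PropStep}}
The tensor produced by one mode is not positive in general. We first show that many modes, taken in succession, produce a nearly isotropic viscosity of any size. We call a frame $(\omega,\ee)$ \emph{rational} if $\omega$ is a multiple of an integer vector.

\begin{lemma}\label{LemRG}
Let $\nu>0$. There exist $K\ge1$, $\tau_*>0$ and $\Ns_*\in\mathscr{A}_K$, with $P_\xi\Ns_*[\xi]P_\xi=\nu|\xi|^2P_\xi$, such that the following holds. For every $\delta'>0$ there are arbitrarily large $J$ and rational frames $(\omega_i,\ee_i)_{i=1}^J$ for which the tensors
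\begin{equation}\label{recursion}
\Ns_0\triangleq0,\qquad\Ns_i\triangleq\Ns_{i-1}+\epsilon^2\Tc_{\omega_i,\ee_i}(\Ns_{i-1}),\qquad\epsilon^2\triangleq\tau_*/J,
\end{equation}
belong to $\mathscr{A}_K$ and satisfy $|\Ns_J-\Ns_*|\le\delta'$.
\end{lemma}

\begin{proof}
Suppose that $P_\xi\Ns[\xi]P_\xi=\nu_0|\xi|^2P_\xi$ with $\nu_0\ge0$, and put $a\triangleq1+1_{\{m=1\}}\nu_0$. Then $b=e^{-as}\ee$. Solving \eqref{bA} along $\omega$, with the help of \eqref{normal}, and then on $\omega^\perp$, we find
\[
b_A=e^{-as}\big[m\,a\,s^2(\omega\cdot A\omega)\ee+s\,v_A\big],\qquad v_A\triangleq-A\ee+2\omega(\omega\cdot A\ee).
\]
It follows that
\[
\Tc_{\omega,\ee}(\Ns)A=-\frac{1}{2a^2}\big[2m(\omega\cdot A\omega)\,\ee\otimes\ee+\ee\otimes v_A+v_A\otimes\ee\big].
\]
Let $\overline{\Tc}$ denote the average of $\Tc_{\omega,\ee}$ over all frames with respect to the Haar measure. For the present $\Ns$, the tensor $\overline{\Tc}(\Ns)$ is isotropic and takes symmetric values. Hence it has the form $A\mapsto c_1(A+A^{\top})+c_2(\operatorname{tr}A)\mathrm{Id}$, and its projected symbol is $c_1|\xi|^2P_\xi$.

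To find $c_1$, let $S$ be symmetric and trace-free with $|S|=1$. Denoting averages by $\langle\cdot\rangle$, we have $\langle|S\ee|^2\rangle=\frac13$ and $\langle(\ee\cdot S\ee)^2\rangle=\frac2{15}$. Completing $(\omega,\ee)$ to a basis, we deduce $\langle(\omega\cdot S\omega)(\ee\cdot S\ee)\rangle=-\frac1{15}$ and $\langle(\omega\cdot S\ee)^2\rangle=\frac1{10}$. Therefore
\[
2c_1=\frac1{a^2}\big\langle-m(\omega\cdot S\omega)(\ee\cdot S\ee)+|S\ee|^2-2(\omega\cdot S\ee)^2\big\rangle=\frac{m+2}{15a^2}>0 .
\]
Consequently, the solution of $\frac{d}{d\tau}\Ns(\tau)=\overline{\Tc}(\Ns(\tau))$ with $\Ns(0)=0$ is isotropic. Its projected symbol is $\nu_0(\tau)|\xi|^2P_\xi$, where
\begin{equation}\label{RG}
\frac{d\nu_0}{d\tau}=\frac{m+2}{30}\big(1+1_{\{m=1\}}\nu_0\big)^{-2},\qquad\nu_0(0)=0 .
\end{equation}
The function $\nu_0$ reaches $\nu$ at a finite time $\tau_*$. We set $\Ns_*\triangleq\Ns(\tau_*)$ and $K\triangleq1+\max_{[0,\tau_*]}|\Ns(\tau)|$. Then $\mathscr{A}_K$ contains the $\frac14$-neighborhood of the curve $\Ns([0,\tau_*])$.

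Rational frames are dense. Given $\delta''>0$, we can thus choose $p$ rational frames such that the mean of the corresponding $\Tc_{\omega,\ee}$ differs from $\overline{\Tc}$ by at most $\delta''$, uniformly on $\mathscr{A}_K$. We repeat these frames periodically. As long as the iterates stay in the above neighborhood,
\[
\Ns_{i+p}=\Ns_i+p\epsilon^2\big(\overline{\Tc}(\Ns_i)+O(\delta''+p\epsilon^2)\big).
\]
The discrete Gronwall inequality gives $|\Ns_i-\Ns(i\epsilon^2)|\le C(\delta''+p\epsilon^2)$ for $i\le J$, with $C$ depending only on $\nu$. We take $\delta''$ small and then $J$ large.
\end{proof}

For $m=1$, \eqref{RG} gives $(1+\nu_0)^3=1+\frac{3}{10}\tau$, a cubic law of the type predicted in \cite{FNS77,YO86}. The next proposition removes one mode. In it, we write
\[
\norm{(u,\F)}\triangleq\norm{u}_{C([0,T'];H^6)}+\norm{\F}_{C^{1/4}([0,T];H^8)} .
\]

\begin{proposition}\label{PropStep}
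For every $K\ge1$ there exists $\epsilon_0>0$ with the following property. Let $\epsilon\in(0,\epsilon_0]$, let $k\in\mathbb{Z}^3\setminus\{0\}$, and let $(\omega,\ee)$ be a frame with $\omega=k/|k|$. Suppose that $\Ns$ and $\Ns^+\triangleq\Ns+\epsilon^2\Tc_{\omega,\ee}(\Ns)$ belong to $\mathscr{A}_K$. Fix $0<T\le T'$, $R>0$ and $\delta\in(0,1)$. For a positive integer multiple $\kappa$ of $k$ and a Brownian motion $B$, put
\[
\W_\kappa(t,x)\triangleq2\epsilon\lambda^{2m}\,\ee\cos(\kappa\cdot x)\,B(t\wedge T),\qquad\lambda=|\kappa| .
\]
If $\lambda$ is sufficiently large, then there exist $R'>0$ and an event of probability at least $1-\delta$, determined by $B$, on which the following holds. Whenever $U$ is a strong solution of $\mathrm{E}(\Ns^+,\F)$ with $\norm{(U,\F)}\le R$, the equation $\mathrm{E}(\Ns,\F+\W_\kappa)$ has a strong solution $u$ on $[0,T']$ with $u(0)=U(0)$ and
\[
\norm{(u,\F+\W_\kappa)}\le R',\qquad\mathrm{d}(u,U)\le\delta .
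\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThmA} assuming Proposition \ref{PropStep}]
Take $K,\tau_*,\Ns_*$ from Lemma \ref{LemRG}, so that \eqref{eddy} is $\mathrm{E}(\Ns_*,\F)$. Its solutions $U$ with data in $\mathscr{D}$ are bounded in $H^6$, and hence in $\norm{\cdot}_*$.

A function $U+w$ solves $\mathrm{E}(\Ns_J,\F)$ if $w$ solves \eqref{weq} with
\[
\Ns=\Ns_J,\qquad Z=0,\qquad V=U,\qquad F=\chi(\Ns_J-\Ns_*)\nabla U,\qquad g=0,
\]
and any large $\kappa$. By Proposition \ref{PropStab} and Lemma \ref{LemCont}, there is $\delta'>0$ such that $|\Ns_J-\Ns_*|\le\delta'$ implies the following: $\mathrm{E}(\Ns_J,\F)$ has uniformly bounded strong solutions $u_J$ on $[0,T']$ with $\mathrm{d}(u_J,U)\le\delta/2$. We fix $J$ and the frames as in Lemma \ref{LemRG} for this $\delta'$, with $J$ so large that $\epsilon\le\epsilon_0(K)$.

We now choose $\kappa_J,\kappa_{J-1},\dots,\kappa_1$ in this order, with independent Brownian motions $B^i$. Put $\F_i\triangleq\F+\sum_{l>i}\W_{\kappa_l}$. Suppose that on an event $\Omega_i$, with $\Omega_J=\Omega$, the equation $\mathrm{E}(\Ns_i,\F_i)$ has strong solutions $u_i$ with $\norm{(u_i,\F_i)}\le R_i$ for all data in $\mathscr{D}$, where $R_i$ is deterministic.

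We apply Proposition \ref{PropStep} with $\Ns=\Ns_{i-1}$, the frame $(\omega_i,\ee_i)$, the bound $R_i$ and the tolerance $\delta/(2J)$. It gives $\kappa_i$ with $|\kappa_i|\ge\lambda_*$, a bound $R_{i-1}$, and an event $\Omega_{i-1}\subset\Omega_i$ with $\mathbf{P}(\Omega_i\setminus\Omega_{i-1})\le\delta/(2J)$. On $\Omega_{i-1}$ the same statement holds at level $i-1$, and $\mathrm{d}(u_{i-1},u_i)\le\delta/(2J)$.

At level $0$ the equation is \eqref{main} with a Kolmogorov noise. The total exceptional probability is at most $\delta/2$, and $\mathrm{d}(u_0,U)\le\delta$.
\end{proof}

\subsection{Proof of Proposition \ref{PropStep}}
We construct an approximate solution and then apply Proposition \ref{PropStab}. Below, $\Lambda=\Lambda_{\Ns}$ and $\Tc=\Tc_{\omega,\ee}(\Ns)$.

\subsubsection{Choice of parameters}
We set $\epsilon_0\triangleq\sqrt{\eta(K)}/10$. Let
\[
\Ms_\lambda(t,\xi)\triangleq\lambda^{-2m}\Lambda(t,\lambda\xi),\qquad\partial_\tau\triangleq\lambda^{-2m}\partial_t .
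\]
We abbreviate the value and the derivative at $\xi=\omega$ by $\Ms_\lambda$ and $\Ms_\lambda'$. The identity \eqref{normal} holds for $\Ms_\lambda$ as well. For $t\le T$, the symbol $\Ms_\lambda(t,\cdot)$ converges smoothly near $\omega$ to \eqref{Minf} as $\lambda\to\infty$.

We define the following processes, all with zero initial values:
\begin{equation}\label{Zs}
\begin{aligned}
&dZ=-\lambda^{2m}\Ms_\lambda Z\,dt+\epsilon\lambda^m\chi\,\ee\,dB,\qquad(\partial_\tau+\Ms_\lambda)Z_1=Z,\qquad(\partial_\tau+\Ms_\lambda)Z_3=Z_1,\\
&(\partial_\tau+\Ms_\lambda)Z_2[A]=\Ms_\lambda'[A^{\top}\omega]Z_1-AZ+2\omega(\omega\cdot AZ).
\end{aligned}
\end{equation}
Here $Z_2[A]$ is linear in the constant matrix $A$. The vectors $Z,Z_1,Z_3$ are orthogonal to $\omega$. By \eqref{normal},
\[
(\partial_\tau+1)(\omega\cdot Z_2[A])=(\partial_\tau+1)(\omega\cdot AZ_1),
\]
and therefore
\begin{equation}\label{Z2normal}
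\omega\cdot Z_2[A]=\omega\cdot AZ_1 .
\end{equation}
The shear flow $z\triangleq2\lambda^mZ\cos\theta$ satisfies $dz+\Lambda z\,dt=d\W_\kappa$ and $\Q(z,z)=0$.

Let $\Xi\triangleq1+|Z|+|Z_1|+|Z_2|+|Z_3|$. We also introduce
\begin{align*}
\Sigma_1(t)A&\triangleq2(Z\otimes Z_2[A]+Z_2[A]\otimes Z)+\epsilon^2\chi\,\Tc A,\\
\Sigma_2(t)&\triangleq2\lambda^{2-2m}(Z_1\otimes Z_1-Z\otimes Z_3-Z_3\otimes Z).
\end{align*}
The next lemma is proved in the Appendix.

\begin{lemma}\label{LemProb}
There exist $M\ge1$, independent of $\lambda$, and numbers $o_\lambda\to0$ such that, for all large $\lambda$, the following hold with probability at least $1-\delta$:
\begin{enumerate}
\item $Z$ satisfies \eqref{HZ}, and $\norm{\Xi}_{L^{16}_t}+\norm{B}_{C^{1/4}([0,T])}\le M$;
\item $\sup_{t\le T'}\big|\int_0^t\Sigma_i\,ds\big|\le o_\lambda$ for $i=1,2$;
\item $\lambda^m\norm{\Xi-1}_{L^8(T+1,T')}\le o_\lambda$.
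\end{enumerate}
\end{lemma}

From now on we work on this event. All estimates are deterministic and uniform over the pairs $(U,\F)$ in the statement.

\subsubsection{Mollification}
Fix $\delta_1\in(0,1)$, to be chosen at the end. We have $|\hat U(t,n)|\lesssim R|n|^{-6}$. By the equation, each coefficient $\hat U(\cdot,n)$ is bounded in $C^{1/4}([0,T'])$, uniformly in $U$. We truncate in frequency and mollify in time. This produces an integer $L$ and a real, divergence-free trigonometric polynomial $\bar U$ of degree at most $L$ with
\begin{equation}\label{moll}
\norm{U-\bar U}_*\le\delta_1,\qquad\norm{\bar U}_{C^1_{t,x}}\le C_{\delta_1}.
\end{equation}
Neither $L$ nor $C_{\delta_1}$ depends on $U$ or $\lambda$. We put
\[
\alpha\triangleq\omega\cdot\bar U,\qquad A\triangleq\nabla\bar U,\qquad\beta\triangleq\nabla\alpha=A^{\top}\omega .
\]

In the rest of this proof, $O(\lambda^a)$ denotes a trigonometric polynomial in $x$ of degree at most $4L$ whose coefficients are bounded by $C\lambda^a\Xi(t)^2$. The constant $C$ may depend on $\delta_1$ but not on $\lambda$. For large $\lambda$ all such frequencies lie in $\Gamma$. Hence, if $G$ is such a polynomial, $j\in\{1,2\}$, and c.c.\ denotes the complex conjugate, then \eqref{Ynorm} gives
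\begin{equation}\label{envelope}
\norm{Ge^{ij\theta}+\text{c.c.}}_{\Y}\lesssim_L\lambda^{-m}\norm{\operatorname{Re}G}_{L^8_tL^\infty_x}+\lambda^{-m-1}\norm{\operatorname{Im}G}_{L^8_tL^\infty_x} .
\end{equation}

\subsubsection{Perturbation}
Let $D\triangleq-i\nabla$. A multiplier with symbol $a(\xi)$ acts on $Ge^{i\theta}$ by applying $a(\kappa+D)$ to $G$. We define
\[
\Phi_1\triangleq-i\alpha Z_1,\qquad\Phi_2\triangleq Z_2[A]-\lambda^{2-2m}\alpha^2Z_3,\qquad\Phi\triangleq Z+\lambda^{1-2m}\Phi_1+\lambda^{-2m}\Phi_2 .
\]
Note that $\Phi_1$ is purely imaginary and $\Phi_2$ is real. We then set
\[
\Psi\triangleq P_{\kappa+D}\Phi,\qquad Y\triangleq\lambda^m\Psi e^{i\theta}+\text{c.c.},\qquad y\triangleq Y-z .
\]
The field $Y$ is divergence-free. By \eqref{Z2normal}, $\omega\cdot\Phi_2=\beta\cdot Z_1=-D\cdot\Phi_1$. Thus $(\kappa+D)\cdot\Phi=\lambda^{-2m}D\cdot\Phi_2$, and
\begin{equation}\label{PsiPhi}
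\Psi=\Phi+O(\lambda^{-2m-1}).
\end{equation}

The temporal corrector is
\begin{equation}\label{tempcorr}
\tilde U(t)\triangleq-\int_0^t\PP\Div(\Sigma_1A+\alpha^2\Sigma_2)\,ds .
\end{equation}
We integrate by parts in time and use \eqref{moll} and Lemma \ref{LemProb}(2). This shows that $\tilde U$, which has degree at most $2L$, tends to zero uniformly as $\lambda\to\infty$.

The approximate solution is $z+V$, where $V\triangleq U+y+\tilde U$. We have
\[
\norm{y}_{[8]}\le2\lambda^{1-m}\norm{\bar U}_*\norm{Z_1}_{L^8_t}+o(1)\qquad\text{as }\lambda\to\infty .
\]
Therefore, for large $\lambda$,
\begin{equation}\label{Vbound}
\norm{y}_{[8]}+\norm{V}_{[8]}\le M_1,
\end{equation}
where $M_1\ge M$ depends on $R,M,T'$ but not on $\delta_1$ or $\lambda$.

\subsubsection{Reynolds stress}
The function $u=z+V+w$ solves $\mathrm{E}(\Ns,\F+\W_\kappa)$ with $u(0)=U(0)$ if $w$ solves \eqref{weq} with the right side $-(\mathcal{R}_1+\mathcal{R}_2+\mathcal{R}_3)$. Here, with $W\triangleq U-\bar U+\tilde U$,
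\begin{align*}
\mathcal{R}_1&\triangleq(\partial_t+\Lambda)y+2\Q(\bar U,Y),\\
\mathcal{R}_2&\triangleq\Q(Y,Y)+\partial_t\tilde U+\epsilon^2\chi\,\PP\Div(\Tc\nabla\bar U),\\
\mathcal{R}_3&\triangleq2\Q(W,z)+2\Q(W,y)+\Q(2U+\tilde U,\tilde U)+\Lambda\tilde U+\epsilon^2\chi\,\PP\Div\big(\Tc\nabla(U-\bar U)\big).
\end{align*}
The path $\F$ has cancelled. By the \emph{size} of an error we mean $\norm{F}_{[4]}+\norm{g}_{\Y}$ for some representation of it as $\PP\Div F+\PP g$.

\emph{The linear error.} We have $\mathcal{R}_1=\PP(\lambda^m(G_1+G_2)e^{i\theta}+\text{c.c.})$, where
\[
G_1=(\partial_t+\Lambda(\kappa+D))(\Phi-Z),\qquad G_2=P_{\kappa+D}\big[i\lambda\alpha\Psi+(\bar U\cdot\nabla)\Psi+A\Psi\big].
\]
On polynomials of bounded degree,
\[
\Lambda(\kappa+D)=\lambda^{2m}\big(\Ms_\lambda+\lambda^{-1}\Ms_\lambda'[D]+O(\lambda^{-2})\big).
\]
The terms in which $\partial_t$ falls on $\bar U$ are $O(\lambda^{1-2m})$. Hence \eqref{Zs} gives
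\[
G_1=-i\lambda\alpha Z-AZ+2\omega(\omega\cdot AZ)-\lambda^{2-2m}\alpha^2Z_1+O(\lambda^{-1}).
\]
The derivative of $P_\xi$ at $\omega$ in the direction $\beta$ maps $Z$ to $-\omega(\beta\cdot Z)=-\omega(\omega\cdot AZ)$. Expanding $P_{\kappa+D}$ in the same way, we get
\[
G_2=i\lambda\alpha Z-\omega(\omega\cdot AZ)+P_\omega AZ+\lambda^{2-2m}\alpha^2Z_1+O(\lambda^{-1}).
\]
Thus $G_1+G_2=O(\lambda^{-1})$. By \eqref{envelope}, the size of $\mathcal{R}_1$ tends to zero.

\emph{The oscillation error.} We split
\[
Y\otimes Y=2\lambda^{2m}\operatorname{Re}(\Psi\otimes\bar\Psi)+\lambda^{2m}(\Psi\otimes\Psi\,e^{2i\theta}+\text{c.c.}).
\]
Since $\Phi_1$ is imaginary, \eqref{PsiPhi} gives
\[
2\lambda^{2m}\operatorname{Re}(\Psi\otimes\bar\Psi)=2\lambda^{2m}Z\otimes Z+\Sigma_1A+\alpha^2\Sigma_2-\epsilon^2\chi\,\Tc A+O(\lambda^{-1}).
\]
The first term on the right is constant in $x$. The next three are cancelled in $\mathcal{R}_2$, by \eqref{tempcorr}.

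For the second harmonic we use $i\kappa\cdot\Psi=-\Div\Psi$ to obtain
\begin{align*}
\lambda^{2m}e^{-2i\theta}\Div(\Psi\otimes\Psi\,e^{2i\theta})&=\lambda^{2m}\big[(\Psi\cdot\nabla)\Psi-\Psi\Div\Psi\big]\\
&=\lambda\big[(Z\cdot\nabla)\Phi_1-Z\Div\Phi_1\big]+O(1).
\end{align*}
The leading term is purely imaginary. By \eqref{envelope}, this harmonic has size at most $C\lambda^{-m}$. Hence the size of $\mathcal{R}_2$ tends to zero.

\emph{The remaining errors.} We split $W=W^0+W^{\ne}$ into its frequencies inside and outside $\Gamma$. Then $2\Q(W^0,z)=\PP g$, where only the harmonics $j=\pm1$ occur:
\[
g_{q,\pm1}=i\lambda^m\big[(q\cdot Z)W_{q,0}\pm(\kappa\cdot W_{q,0})Z\big].
\]
By \eqref{Ynorm}, $\norm{g}_{\Y}\lesssim\norm{Z}_{L^8_t}\norm{W}_*$. By \eqref{zone},
\[
\norm{W^{\ne}\otimes z}_{[4]}\lesssim\lambda^{m-2}\norm{Z}_{L^4_t}\norm{W}_* .
\]
The other terms of $\mathcal{R}_3$ are estimated by \eqref{algebra}, \eqref{moll}, \eqref{Vbound} and $\tilde U\to0$. Altogether, the total error has size at most
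\begin{equation}\label{total}
C_1\delta_1+o(1)\qquad\text{as }\lambda\to\infty,
\end{equation}
where $C_1$ does not depend on $\delta_1$.

\subsubsection{Conclusion}
Take $\lambda_0,\delta_0,C_0$ from Proposition \ref{PropStab} for the bound $M_1$. We choose $\delta_1$ small and then $\lambda$ large. By \eqref{total}, we obtain a solution $w$ of \eqref{weq} with $\norm{w}_{[8]}$ as small as we wish.

Then $u=U+z+y+\tilde U+w$ is a solution whose norm in $L^8_t\X^0$ is bounded by a deterministic constant, which depends on $\lambda$. Lemma \ref{LemCont} and Lemma \ref{LemProb}(1) show that $u$ is strong and give the bound $R'$.

The frequencies of $z$ and $y$ are at least $\lambda/2$, so $\norm{z+y}_{L^8_tH^{-2}}\lesssim\lambda^{m-2}$. By Lemma \ref{LemProb}(3), $z+y$ also tends to zero in $L^8(T+1,T';\X^0)$. Hence $\mathrm{d}(u,U)\le\delta$ once $\delta_1$ is small and $\lambda$ is large. \qed

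\section{Proof of Proposition \ref{PropStab}}\label{SecStab}

\subsection{Proof of Proposition \ref{PropStab} assuming Proposition \ref{PropLin}}

\begin{proposition}\label{PropLin}
For every $K\ge1$ there exists $\eta>0$ such that the following holds. Let $\Ns\in\mathscr{A}_K$, let $\lambda$ be large depending on $K$, let $Z$ satisfy \eqref{HZ}, and let $\mu\ge1$. Then the solution of
\begin{equation}\label{lin}
\partial_tw+(\Lambda+\mu)w+2\Q(z,w)=\PP\Div F+\PP g,\qquad w(0)=0,
\end{equation}
satisfies, with $C$ depending only on $K,M,T'$,
\[
\norm{w}_{[8]}\le C(\mu^{-1/12}+\lambda^{-1/2})\norm{F}_{[4]}+C\norm{g}_{\Y} .
\]
\end{proposition}

Assume this result. The function $w'\triangleq e^{-\mu t}w$ must solve \eqref{lin} with the forcing
\[
F'=e^{-\mu t}F-V\otimes w'-w'\otimes V-e^{\mu t}w'\otimes w',\qquad g'=e^{-\mu t}g .
\]
We fix $\mu$ and $\lambda_0$ so that $C(\mu^{-1/12}+\lambda_0^{-1/2})M\le\frac18$. By \eqref{algebra}, if $\delta_0$ is small, then the resulting map is a contraction on a ball of radius comparable to $\norm{F}_{[4]}+\norm{g}_{\Y}$ in the norm $\norm{\cdot}_{[8]}$. This proves Proposition \ref{PropStab}. \qed

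\subsection{Proof of Proposition \ref{PropLin}}
The equation \eqref{lin} decouples over $q\in\Gamma$. We fix $q$ and drop it from the notation, writing
\[
w_j=w_{q,j},\qquad\varrho=\varrho_q,\qquad\gamma=\gamma_q,\qquad P_j=P_{q+j\kappa},\qquad\Lambda_j=\Lambda(t,q+j\kappa),\qquad\zeta=|Z| .
\]
If $q=0$, then $w_0=0$. In all differential inequalities below, $c$ and $C$ depend only on $K$.

For divergence-free $w$, the $j$-th coefficient of $2\Q(z,w)$ is $i\lambda^mP_jr_j$, where
\begin{equation}\label{coupling}
r_j=(q\cdot Z)(w_{j-1}+w_{j+1})+\big(\kappa\cdot(w_{j-1}-w_{j+1})\big)Z .
\end{equation}
This coupling is bounded on $\ell^1(\mathbb{Z})$, so the system for each $q$ is uniquely solvable. Incompressibility gives
\begin{equation}\label{incomp}
\kappa\cdot w_j=-\frac{q\cdot w_j}{j}\qquad(j\ne0).
\end{equation}
It follows that
\begin{equation}\label{crude}
\sum_j|r_j|\le C\zeta\Big((\lambda+\varrho)|w_0|+\varrho\sum_{j\ne0}|w_j|\Big).
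\end{equation}

\subsubsection{Removal of the higher harmonics of $F$}
Let $w^\flat$ solve \eqref{lin} with $z=0$, $g=0$, and only the harmonics $j\ne0$ of $F$. By \eqref{coercive} and \eqref{zone}, $|w^\flat|_q$ is bounded by the time convolution of $|F|_q$ with $Cs^{-1/(2m)}e^{-c\lambda^{2m}s}$. Young's inequality gives
\begin{equation}\label{flat}
\big\lVert|w^\flat|_q\big\rVert_{L^4_t}\lesssim\lambda^{-m}\big\lVert|F|_q\big\rVert_{L^4_t},\qquad\big\lVert|w^\flat|_q\big\rVert_{L^8_t}\lesssim\lambda^{-3/4}\big\lVert|F|_q\big\rVert_{L^4_t} .
\end{equation}
We replace $w$ by $w-w^\flat$ and keep the letter $w$. Since $w^\flat_0=0$, \eqref{crude} shows that the new $w$ is forced by $\PP g$ and by a term whose norm in $\ell^1(\mathbb{Z})$ is at most $C\varrho\Theta$. Here
\begin{equation}\label{Theta}
\Theta\triangleq|F|_q+\lambda^m\zeta|w^\flat|_q,\qquad\norm{\Theta}_{L^3_t}\lesssim_{M,T'}\big\lVert|F|_q\big\rVert_{L^4_t} .
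\end{equation}

We next construct a quantity $E\ge0$ with $E(0)=0$ such that
\begin{equation}\label{Eineq}
\dot E\le\big(-c\varrho^2-\mu+C\min\{\varrho,\lambda\}^2\zeta^2\big)E+C(\Theta^2+\gamma^2).
\end{equation}
We put $\rho\triangleq C_2\varrho/\lambda$, where $C_2=C_2(K)\ge2$ is fixed below, and we distinguish two cases.

\subsubsection{The case $\rho\le1$}
Here the parity of $z$ is used. For $j\ge0$ let $w_j^\pm\triangleq w_j\pm w_{-j}$. We define
\[
\ell\triangleq|w_0|,\qquad H\triangleq\sum_{j\ne0}|w_j|,\qquad h\triangleq\sum_{j\ge1}\big(|w_j^+|+\rho|w_j^-|\big),\qquad E\triangleq\ell^2+h^2 .
\]
Note that $\varrho H\le\lambda h$.

By \eqref{incomp}, $\kappa\cdot w_j^-=-(q\cdot w_j^+)/j$ for $j\ge1$, while $w_0^-=0$. Thus \eqref{coupling} yields
\[
r_0=(q\cdot Z)w_1^++(q\cdot w_1^+)Z,
\]
and, for $j\ge1$,
\[
r_j+r_{-j}=(q\cdot Z)(w_{j-1}^++w_{j+1}^+)+\big(\kappa\cdot(w_{j-1}^--w_{j+1}^-)\big)Z .
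\]
Together with \eqref{crude}, this gives
\begin{equation}\label{parity}
|r_0|\le C\varrho\zeta h,\qquad\sum_{j\ge1}|r_j+r_{-j}|+\frac{\varrho}{\lambda}\sum_{j\ne0}|r_j|\le C\varrho\zeta(\ell+h).
\end{equation}
The only coupling of order $\lambda$ in \eqref{coupling} is the one from $w_0$ to $w_1^-$, and $w_1^-$ has the small weight $\rho$ in $h$.

The symbols are even in $\xi$, and $|q|\le\lambda/2$. Hence, for $j\ge1$,
\[
|P_j-P_{-j}|\le C\frac{\varrho}{\lambda},\qquad|\Lambda_j-\Lambda_{-j}|\le C\frac{\varrho}{\lambda}(j\lambda)^{2m} .
\]
We write
\[
\Lambda_jw_j\pm\Lambda_{-j}w_{-j}=\Lambda_jw_j^\pm\pm(\Lambda_{-j}-\Lambda_j)w_{-j} .
\]
In the derivative of $|w_j^+|+\rho|w_j^-|$, the first term contributes at most
\[
-c(j\lambda)^{2m}\big(|w_j^+|+\rho|w_j^-|\big),
\]
by \eqref{coercive} and \eqref{zone}. The second term contributes at most
\[
C\frac{\varrho}{\lambda}(j\lambda)^{2m}\big(|w_j^+|+|w_j^-|\big)\le\frac{C}{C_2}(j\lambda)^{2m}\big(|w_j^+|+\rho|w_j^-|\big).
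\]
We fix $C_2$ so large that this is absorbed by half of the first contribution.

We treat $P_jr_j\pm P_{-j}r_{-j}$ and $P_jg_j\pm P_{-j}g_{-j}$ by the same splitting. Summing over $j$ and using \eqref{parity} and \eqref{Ynorm}, we obtain
\begin{align*}
\dot\ell&\le-(\tfrac12\varrho^2+\mu)\ell+C\lambda^m\varrho\zeta h+C\varrho\Theta,\\
\dot h&\le-(c\lambda^{2m}+\mu)h+C\lambda^m\varrho\zeta(\ell+h)+C\varrho\Theta+C\lambda^m\gamma .
\end{align*}
We multiply these by $\ell$ and $h$ respectively and add. Every term that contains $\zeta$ has the factor $\lambda^mh$, and
\[
C\lambda^m\varrho\zeta h(\ell+h)\le\tfrac c4\lambda^{2m}h^2+C'\varrho^2\zeta^2E .
\]
Since $\varrho\le\lambda\le\lambda^m$, Young's inequality gives \eqref{Eineq}.

It remains to recover the unweighted sum $H$. From \eqref{crude} and $\varrho H\le\lambda h$,
\[
\dot H\le-c\lambda^{2m}H+C\lambda^{m+1}(\zeta\sqrt E+\gamma)+C\lambda\Theta .
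\]
Because $m\ge1$, Young's inequality for convolutions gives
\begin{equation}\label{recover}
\big\lVert|w|_q\big\rVert_{L^8_t}\lesssim_{K,M,T'}\norm{\sqrt E}_{L^\infty_t}+\norm{\gamma}_{L^8_t}+\lambda^{1-\frac{19m}{12}}\norm{\Theta}_{L^3_t} .
\end{equation}

\subsubsection{The case $\rho>1$}
Now $\lambda\le C_2\varrho$. We take $h\triangleq|w|_q$ and $E\triangleq h^2$. By \eqref{coercive}, \eqref{zone} and \eqref{crude},
\[
\dot h\le-(\tfrac12\varrho^{2m}+\mu)h+C\lambda^m\varrho\zeta h+C\varrho\Theta+C\lambda^m\gamma .
\]
Moreover,
\[
C\lambda^m\varrho\zeta\le\tfrac18\varrho^{2m}+C'\lambda^{2m}\varrho^{2-2m}\zeta^2\le\tfrac18\varrho^{2m}+C''\lambda^2\zeta^2 .
\]
This gives \eqref{Eineq}. In this case \eqref{recover} is trivial.

\subsubsection{Integration}
Let $\sigma\triangleq\min\{\varrho/\lambda,1\}$. Then $\sigma^2\log\lambda\le\log\varrho+1$. Indeed, this is clear for $\varrho\ge\lambda$, and otherwise $\log\lambda=\log\varrho+\log(1/\sigma)$. By \eqref{HZ},
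\[
C\min\{\varrho,\lambda\}^2\int_s^t\zeta^2\,dr\le C\eta\varrho^2(t-s)+C\eta(\log\varrho+1).
\]
We fix $\eta$ so that $C\eta\le\min\{c/2,\,1/3\}$. This choice depends only on $K$. Gronwall's and H\"older's inequalities applied to \eqref{Eineq} give
\begin{align*}
E(t)&\lesssim\varrho^{1/3}\int_0^te^{-(c\varrho^2/2+\mu)(t-s)}(\Theta^2+\gamma^2)\,ds\\
&\lesssim\frac{\varrho^{1/3}}{(\varrho^2+\mu)^{1/3}}\big(\norm{\Theta}_{L^3_t}^2+\norm{\gamma}_{L^3_t}^2\big)\lesssim\mu^{-1/6}\big(\norm{\Theta}_{L^3_t}^2+\norm{\gamma}_{L^3_t}^2\big).
\end{align*}
We insert this into \eqref{recover}, use \eqref{flat} and \eqref{Theta}, and sum over $q\in\Gamma$. This completes the proof. \qed

\section{Appendix}

\subsection{Past results}
We use the product estimate $\norm{u\otimes u}_{H^6}\lesssim\norm{u}_{L^\infty}\norm{u}_{H^6}$, and the Gaussian concentration inequality in the following form (e.g., \cite{B98}). Let $\phi$ be a measurable function of a Brownian path such that
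\[
|\phi(B+\varphi)-\phi(B)|\le L\norm{\dot\varphi}_{L^2}
\]
for every Cameron-Martin path $\varphi$. Then $\mathbf{P}(\phi>\mathbb{E}\phi+Lr)\le e^{-r^2/2}$ for all $r>0$.

\subsection{Proof of Lemma \ref{LemCont}}
The function $v\triangleq u-\F$ solves
\[
\partial_tv+\Lambda v+\Q(u,u)=-\Lambda\F .
\]
By \eqref{coercive} and $1\le m\le2$,
\[
\frac{d}{dt}\norm{v}_{H^6}^2+c\norm{v}_{H^{6+m}}^2\le C\norm{u}_{L^\infty}^2\norm{u}_{H^6}^2+C\norm{\F}_{H^8}^2 .
\]
Galerkin approximation gives a local strong solution. Gronwall's inequality bounds it in $H^6$ in terms of $\norm{u}_{L^2_tL^\infty_x}$, which yields the continuation criterion.

If $u_1,u_2\in L^8_t\X^0$ are two solutions with the same data, then Duhamel's formula and \eqref{coercive} give
\[
\norm{(u_1-u_2)(t)}_{\X^0}\lesssim\int_0^t(t-s)^{-1/2}\big(\norm{u_1}_{\X^0}+\norm{u_2}_{\X^0}\big)\norm{u_1-u_2}_{\X^0}\,ds .
\]
The kernel lies in $L^{8/7}$, with small norm on short intervals. By the inequalities of Young and H\"older, $u_1=u_2$ on a short interval, and then everywhere by iteration. \qed

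\subsection{Proof of Lemma \ref{LemProb}}
Let $\mathbf{Z}\triangleq(Z,Z_1,Z_2,Z_3)$. By \eqref{Zs} and \eqref{coercive},
\begin{equation}\label{kernel}
\mathbf{Z}(t)=\epsilon\lambda^m\int_0^{t\wedge T}\mathbf{b}(t,s)\,dB_s,\qquad|\mathbf{b}(t,s)|\le Ce^{-\lambda^{2m}(t-s)/4} .
\end{equation}
The first component of $\mathbf{b}$ is bounded by $e^{-\lambda^{2m}(t-s)/2}$, so $\mathbb{E}|Z(t)|^2\le\epsilon^2$. All moments of $\mathbf{Z}(t)$ are bounded uniformly in $t$ and $\lambda$. For $t\ge T+1$ they are exponentially small in $\lambda$. Markov's inequality and the H\"older continuity of $B$ give (3) and the bounds by $M$ in (1).

We turn to the second condition in \eqref{HZ}. By Young's inequality, $\phi\triangleq\norm{Z}_{L^2(s,t)}$ satisfies the above Lipschitz condition with $L=2\epsilon\lambda^{-m}$. Also $\mathbb{E}\phi\le\epsilon\sqrt{t-s}$. Taking $r^2=12\log\lambda$, we see that outside an event of probability $\lambda^{-6}$,
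\[
\int_s^t|Z|^2\le2\epsilon^2(t-s)+96\epsilon^2\lambda^{-2m}\log\lambda .
\]
We apply this to all pairs $(s,t)$ on a grid of mesh at most $\lambda^{-2m}$. There are at most $C\lambda^{4m}\le C\lambda^5$ such pairs. Enlarging a general interval to one with endpoints on the grid, we obtain, with probability tending to one,
\[
\int_s^t|Z|^2\le100\epsilon^2(t-s+\lambda^{-2}\log\lambda)\qquad\text{for all }s\le t .
\]
Since $100\epsilon^2\le\eta$, this is \eqref{HZ}.

It remains to prove (2). For $t\le T$, the kernel $\mathbf{b}(t,s)$ is a function of $\tau=\lambda^{2m}(t-s)$. Its components are
\[
b(\tau),\qquad\tau b(\tau),\qquad b_A(\tau),\qquad\tfrac12\tau^2b(\tau),
\]
where $b$ and $b_A$ are as in \eqref{bA}, with $\Ms_\lambda$ in place of $\Ms$. By It\^o's isometry, $\mathbb{E}\Sigma_2(t)=0$ for $t\le T$, because $\tau^2-\frac12\tau^2-\frac12\tau^2=0$. By \eqref{Tdef} and dominated convergence, $\mathbb{E}\Sigma_1(t)\to0$ for $0<t\le T$. Both means tend to zero for $t>T$, and they are uniformly bounded.

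By \eqref{kernel} and Wick's formula, the covariance of $\Sigma_i(t)$ and $\Sigma_i(t')$ is at most $Ce^{-\lambda^{2m}|t-t'|/2}$. Hence $\int_0^t\Sigma_i\,ds\to0$ in $L^2(\Omega)$ for each $t$. These integrals are $\frac12$-H\"older in $t$ with constant $\norm{\Sigma_i}_{L^2_t}$, which is bounded in probability. The convergence is therefore uniform in $t$, in probability. \qed

\end{document}
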